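# Yudovich's theorem fails for the three-dimensional semigeostrophic system

Claude

*Autonomous unpublished manuscript*

**Abstract.** Loeper proved uniqueness of Hölder continuous solutions of the semigeostrophic system on $\mathbb T^3$ and left the uniqueness of weak solutions open. We show that weak solutions are not unique. There is a stationary density, continuous and arbitrarily close to $1$, from which a continuum of bounded Lagrangian solutions start. No force is used. For positive Dini continuous data, by contrast, the local solution is unique among all bounded weak solutions.

## 1. Introduction

Let $\mathbb T^3=\mathbb R^3/\mathbb Z^3$ and $Jv=(-v_2,v_1,0)$. For a probability density $\rho$ on $\mathbb T^3$, let $\Psi[\rho]$ be the convex function, unique up to a constant, such that $\Psi-|x|^2/2$ is periodic and $\nabla\Psi_\#\rho=dx$. It solves $\det D^2\Psi=\rho$ in the Alexandrov sense. The semigeostrophic system in dual variables is
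$$
\partial_t\rho+\operatorname{div}(\rho v)=0,\qquad v=J(\nabla\Psi[\rho]-x).\tag{SG}
$$
A *bounded weak solution* is a bounded distributional solution that is weakly continuous in time.

### Previous results

Global weak solutions go back to Benamou and Brenier [BB]. Loeper [L, Theorems 3.3 and 4.1] proved two results on $\mathbb T^3$:

- A positive Dini continuous datum has a local solution whose potential is bounded in $C^2$.
- Two positive Hölder continuous solutions with the same datum coincide.

Feldman and Tudorascu [FT] proved weak–strong uniqueness on $\mathbb T^2$ under a uniform convexity assumption on the strong solution. For densities bounded away from $0$ and $\infty$ there is a substantial regularity theory [ACDF, F, CGLWZ]. To my knowledge, uniqueness in this class has remained open. It would be the analogue of Yudovich's theorem for the planar Euler equations.

For the planar Euler equations with *unbounded* vorticity, Vishik [V] proved non-uniqueness with a force. Recent preprints remove the force by using cascades of instabilities [C, E1, E2, E3].

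### New results

**Theorem 1.** Let $0<s<1/2$ and $\varepsilon_0>0$. There is a stationary solution $\bar\rho$ of (SG), smooth away from one point, with
$$
|\bar\rho-1|\le\varepsilon_0,\qquad |\bar\rho(x)-\bar\rho(x')|\le \varepsilon_0\Big(\log\frac e{|x-x'|}\Big)^{-s},
$$
and there is a global bounded weak solution $\rho$ with $\rho(0)=\bar\rho$ that is not stationary on any interval $[0,T]$, $T>0$. This solution is transported by a measure-preserving flow, so $|\rho-1|\le\varepsilon_0$ for all time.

The functions $\rho((t-t_0)_+)$, $t_0\ge0$, are therefore distinct solutions with the same datum.

Theorem 1 is the main result. The following complement, in the spirit of [FT], closes the gap between Loeper's existence and uniqueness classes.

**Theorem 2.** If $\rho_0>0$ is Dini continuous, every bounded weak solution with datum $\rho_0$ coincides with Loeper's solution on its interval of existence.

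Thus, for positive data with modulus $(\log(e/r))^{-s}$, local uniqueness holds if $s>1$ and can fail if $s<1/2$. I do not settle the range $1/2\le s\le1$ or the problem on $\mathbb T^2$. I do not claim that the second solution is continuous for $t>0$.

### Method

If the Monge–Ampère operator is replaced by the Laplacian, Yudovich's argument gives uniqueness for bounded densities. The counterexample uses the affine invariance of the determinant, as do Wang's examples of unbounded Hessians [W]. Where $D^2\Psi=\operatorname{diag}(K,K,K^{-2})$, the density equals $1$, but perturbations evolve $K$ times faster.

We nest unstable vortices whose amplitudes tend to zero. Each one slightly increases $K$ in its interior, so that the growth rates tend to infinity. A perturbation of a deep vortex grows, excites the next one outward, and reaches a fixed scale in bounded time. Consecutive vortices are nearly resonant. This makes the transmitted signal too large to be cancelled by the later, uncontrolled motion of the inner vortices.

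An outward cascade through nested unstable vortices is also the scheme of Coiculescu [C] for the Euler equations. No result of [C, E1, E2, E3] is used here. Our use of a weak and a strong norm follows an idea of Bardos, Guo and Strauss [BGS].

## 2. Preliminaries and proof of Theorem 2

We use three standard facts. "Even" means invariant under $x\mapsto-x$.

**(F1)** The field $\nabla\Psi[\rho]-x$ is bounded independently of $\rho$. Weak convergence of densities implies $L^2$ convergence of these fields. Hence a uniformly bounded sequence of weak solutions has a subsequence converging, weakly at every time, to a weak solution [BB, L].

**(F2)** Every bounded even datum has a global even bounded weak solution. Indeed, on successive time intervals of length $\delta$, transport the density by the velocity frozen at the left endpoint and mollified with an even kernel. Then let $\delta\to0$, as in [BB, F].

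**(F3)** The velocity is bounded, divergence free and, by convexity, bounded in $BV$. By [A] it has a unique measure-preserving Lagrangian flow $X_t$. Bounded solutions of the associated transport equation are unique and are carried by this flow.

Almost every trajectory spends zero time in a given null set. So the chain rule for a given Lipschitz function holds along almost every trajectory.

The next lemma replaces all regularity theory for the Monge–Ampère equation. Its integrations by parts are familiar from Kähler geometry; compare [Be].

**Lemma 3.** Let $\Psi=\Psi[\rho]$ and $\bar\Psi=\Psi[\bar\rho]$, with $\rho$ bounded and $\bar\Psi\in C^2$. Put
$$
\phi=\Psi-\bar\Psi,\quad \bar A=\operatorname{cof}D^2\bar\Psi,\quad \mathcal E=-\int\phi(\rho-\bar\rho),\quad \mathcal N=\rho-\bar\rho-\operatorname{div}(\bar A\nabla\phi).
$$
Then
$$
\int\bar A\nabla\phi\cdot\nabla\phi\le3\mathcal E.\tag{2.1}
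$$
If $\zeta\in C^2(\mathbb T^3)$ and $\pm D^2\zeta\le MD^2\bar\Psi$, then
$$
|\langle\mathcal N,\zeta\rangle|\le2M\mathcal E.\tag{2.2}
$$

*Proof.* By mollification and weak continuity of Monge–Ampère measures, we may assume both potentials are smooth. Let $H,\bar H$ be their Hessians and $N=\nabla\phi\otimes\nabla\phi$.

Let $\mathcal D$ be the symmetric trilinear form with $\mathcal D(B,B,B)=\det B$. It is nonnegative on positive semidefinite matrices. If $B,B'$ are Hessians, the matrix representing $\mathcal D(\cdot,B,B')$ is divergence free. Expanding $\det H-\det\bar H$ and integrating by parts gives
$$
\mathcal E=\int \mathcal D(N,\bar H,\bar H)+\mathcal D(N,\bar H,H)+\mathcal D(N,H,H).
$$
The first integrand is $\frac13\bar A\nabla\phi\cdot\nabla\phi$, which proves (2.1).

Also $\mathcal N=\mathcal D(D^2\phi,D^2\phi,2\bar H+H)$. Hence $\langle\mathcal N,\zeta\rangle=-\int\mathcal D(N,D^2\zeta,2\bar H+H)$, and positivity gives (2.2). ∎

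*Proof of Theorem 2.* Let $\bar\rho$ be Loeper's solution. Since $D^2\bar\Psi\le CI$ and $\bar\rho\ge\min\rho_0$, we have $D^2\bar\Psi\ge cI$. Let $\rho$ be another bounded weak solution, and lift both flows to $\mathbb R^3$.

For bounded densities, the $\dot H^{-1}$ distance is at most a constant times the Wasserstein distance $W_2$ [L, §5]. With (2.1), this gives
$$
\|v-\bar v\|_{2}\le C\|\rho-\bar\rho\|_{\dot H^{-1}}\le CW_2(\rho,\bar\rho)\le C\|X_t-\bar X_t\|_2 .
$$
Since $\bar v$ is Lipschitz and $X_t$ preserves measure, $\|X_t-\bar X_t\|_2\le C\int_0^t\|X_{t'}-\bar X_{t'}\|_2\,dt'$. Gronwall's lemma concludes the proof. ∎

## 3. The model vortex

Work on $\mathbb R^3$ with variable $y$, and put $\partial_\theta=Jy\cdot\nabla$. A function has *mode $k$* if $\partial_\theta f=ikf$. A distribution is *admissible* if it is even and has integral zero. All pairings are bilinear.

For a radius $R$ fixed in Lemma 4, set
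$$
\mathcal A_0=\{1\le|y|\le R\},\quad \mathcal A_1=\{\tfrac12\le|y|\le2R\},\quad \mathcal A=\{\tfrac1{20}<|y|<20R\}.
$$
Let $\mathcal H$ be the Hilbert space of admissible elements of $H^{-3}(\mathbb R^3)$ supported in $\mathcal A_1$. Its norm is written $\|\cdot\|$.

Let $\psi\in C_c^\infty$ be radial, with $\nabla\psi$ supported in $\mathcal A_0$. Fix a smooth radial $\chi_0$ equal to $1$ on $B_1$ and to $0$ outside $B_R$. For small $P=(\epsilon,h)$ put $\kappa=1+\epsilon h$ and
$$
\psi_P=\psi+\frac h2\chi_0\Big(y_1^2+y_2^2-\frac{1+\kappa}{\kappa^2}y_3^2\Big),\qquad \Psi_P=\frac{|y|^2}2+\epsilon\psi_P .
$$
Then $D^2\Psi_P=I$ outside $B_R$, and $D^2\Psi_P=\operatorname{diag}(\kappa,\kappa,\kappa^{-2})$ in $B_1$. Consequently
$$
q_P=(\det D^2\Psi_P-1)/\epsilon
$$
is admissible, axisymmetric and supported in $\mathcal A_0$. It is smooth in $(P,y)$, and $q_0=\Delta\psi$.

Define smooth axisymmetric functions $\Omega_P,g_P$ by $J\nabla\psi_P=\Omega_PJy$ and $J\nabla q_P=g_PJy$. Let $G_P$ be the inverse of $\operatorname{div}(\operatorname{cof}D^2\Psi_P\nabla\,\cdot\,)$ with decay at infinity. The coefficients are a small, smooth, compactly supported perturbation of $I$. So $G_P$ is symmetric, gains two derivatives locally, and depends smoothly on $P$.

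The linearized operator on $\mathcal H$ is
$$
L_P=-\Omega_P\partial_\theta+\mathcal K_P,\qquad \mathcal K_P=g_P\partial_\theta G_P .
$$
The group $U_P(t)=e^{-t\Omega_P\partial_\theta}$ is a differential rotation and has norm at most $C(1+|t|)^3$. The operator $\mathcal K_P$ gains one derivative and is compact. Thus the spectrum of $L_P$ in $\{\operatorname{Re}z>0\}$ consists of isolated eigenvalues of finite multiplicity.

Write $Y=(y_1+iy_2)^2/|y|^2$.

**Lemma 4.** One can choose $R$, $\psi$ and $\gamma>0$ so that the following hold.

1. The spectrum of $L_0$ in $\{\operatorname{Re}z>\gamma/2\}$ consists of two algebraically simple eigenvalues $\Lambda_0\ne\bar\Lambda_0$, with real part $\gamma$.
2. The eigenfunction for $\Lambda_0$ is a smooth function $e_0=f(|y|)Y$. The potential $\Delta^{-1}e_0$ is a nonzero multiple of $|y|^2Y$ near $0$, and of $|y|^{-3}Y$ near infinity.
3. The corresponding left eigenvector is represented by some $\varphi_0\in H^3$ of mode $-2$, with $\langle e_0,\varphi_0\rangle=1$. The function $g_0\partial_\theta\varphi_0$ is a nonzero multiple of $f\bar Y$.

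*Proof.* Put $u=\log|y|$; a dot denotes $d/du$. Take $d$ large, put $\delta=e^{-d}$, and set
$$
\beta_1=3,\quad\beta_2=-2,\quad\beta_3=-1-\beta_4,\quad\beta_4=\delta^3+3\delta^6 .
$$
Then $\sum\beta_j=\sum\beta_je^{3jd}=0$. Fix a smooth probability density $\eta$ supported in $[0,1]$. For $0<\tau\le1$, define a radial function $q_0$, vanishing near the origin, by
$$
\dot q_0=\sum_{j=1}^4\beta_j\eta_\tau(u-jd),\qquad \eta_\tau=\tau^{-1}\eta(\cdot/\tau).
$$
The two identities say that $q_0$ has compact support and integral zero. So $\psi=\Delta^{-1}q_0$ has the required form, with $R=e^{4d+1}$, and
$$
\Omega_0(u)=\frac13\int_{-\infty}^u\big(1-e^{-3(u-u')}\big)\dot q_0(u')\,du' .
$$

The operator $L_0$ commutes with projection onto each spherical harmonic $Y_l^k$. Only even $l$ occur, and $L_0$ vanishes on mode $0$. On functions $|y|^{-5/2}F(u)Y_l^k$ it acts as $-ikT_l$, where
$$
T_lF=\Omega_0F+\frac{\dot q_0}{2p}\int e^{-p|u-u'|}F(u')\,du',\qquad p=l+\tfrac12 .
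$$
Let $c$ be a nonreal eigenvalue. Dividing by $\Omega_0-c$ and iterating shows that each generalized eigenfunction has the form
$$
F=\sum_j\eta_\tau(u-jd)\,F_j\big((u-jd)/\tau\big)
$$
with smooth $F_j$. It therefore suffices to study, on $L^2(\eta\,d\sigma)^4$, the operator
$$
(T_lF)_j(\sigma)=\Omega_0(jd+\tau\sigma)F_j(\sigma)+\frac{\beta_j}{2p}\sum_{j'}\int e^{-p|(j-j')d+\tau(\sigma-\sigma')|}F_{j'}(\sigma')\eta(\sigma')\,d\sigma'.
$$
Its diagonal blocks are self-adjoint. The other blocks have norm at most $Cp^{-1}e^{-p(d-1)}$. So for $l\ge4$ every eigenvalue satisfies $|k\operatorname{Im}c|\le C\delta^{9/2}$, uniformly in $\tau$.

Now let $l=2$ and $\tau\to0$. The operator converges in norm. On functions with $\int F_j\eta=0$, the limit is multiplication by the real numbers
$$
\Omega^j=\tfrac13\sum_{j'<j}\beta_{j'}(1-\delta^{3(j-j')}).
$$
On constants it is the real matrix
$$
\operatorname{diag}(\Omega^j)+\tfrac15\big(\beta_j\delta^{5|j-j'|/2}\big)_{j,j'}
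=\operatorname{diag}\big(\tfrac35,\tfrac35,\tfrac2{15},0\big)+\delta^{5/2}M+O(\delta^3).
$$
The upper left block of $M$ is $\frac15\begin{pmatrix}0&3\\-2&0\end{pmatrix}$. For small $\delta$ the matrix therefore has two real eigenvalues and the two simple eigenvalues
$$
\tfrac35\pm i\tfrac{\sqrt6}5\delta^{5/2}+O(\delta^3).
$$

Fix $\delta$ small, and then $\tau$ small. The operator $T_2$ has simple eigenvalues $c,\bar c$ near these, with $\operatorname{Im}c>0$. The rest of its spectrum is as close to the real axis as we wish. Assertion 1 follows with $\Lambda_0=-2ic$ and $\gamma=2\operatorname{Im}c$. The modes $k=\pm1$ contribute real parts at most $\gamma/2$.

For the eigenfunction $F$, the nonzero function $V=\int e^{-p|u-u'|}F\,du'$ solves the regular equation
$$
\ddot V-p^2V=\dot q_0V/(\Omega_0-c).
$$
It cannot vanish on a half-line. This proves assertion 2.

Finally, $\varphi=\Delta^{-1}(f\bar Y)/(\Omega_0-c)$ satisfies $g_0\varphi=f\bar Y$. Hence the transpose of $L_0$ maps $\varphi$ to $-2i(\Omega_0\varphi-\Delta^{-1}(g_0\varphi))=\Lambda_0\varphi$. Algebraic simplicity gives $\langle e_0,\varphi\rangle\ne0$, and normalizing gives assertion 3. ∎

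**Lemma 5.** For small $P$ there are $\Lambda_P$, $e_P$ and an even $\varphi_P$ with the following properties, where $\ell_P=\langle\cdot,\varphi_P\rangle$.

1. $L_Pe_P=\Lambda_Pe_P$, $\ell_PL_P=\Lambda_P\ell_P$, $\ell_Pe_P=1$, and $\Lambda_P$ is Lipschitz in $P$.
2. $e_P$ has mode $2$ and support in $\mathcal A_0$, and $\varphi_P$ has mode $-2$. As $P\to0$, $e_P\to e_0$ in $C^\infty$ and $\varphi_P\to\varphi_0$ in $H^3$.
3. For real $\xi\in\mathcal H$, the remainder $\xi^\circ=\xi-2\operatorname{Re}(\ell_P(\xi)e_P)$ satisfies
$$
\|e^{tL_P}\xi^\circ\|\le Ce^{\frac34t\operatorname{Re}\Lambda_P}\|\xi\|\qquad(t\ge0).
$$

*Proof.* Since $\mathcal K_P$ gains a derivative, $\mathcal K_PU_P(t)$ and $U_P(t)\mathcal K_P$ are norm continuous in $(t,P)$. Put $\mathcal R_P(z)=\int_0^\infty e^{-zt}U_P(t)\,dt$. On $\{\operatorname{Re}z\ge\gamma/2\}$, the operators $\mathcal K_P\mathcal R_P$ and $\mathcal R_P\mathcal K_P$ are then norm continuous in $P$, uniformly in $z$. By the Riemann–Lebesgue lemma they tend to $0$ as $|z|\to\infty$. We have
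$$
(z-L_P)^{-1}=\mathcal R_P+\mathcal R_P\mathcal K_P\mathcal R_P(I-\mathcal K_P\mathcal R_P)^{-1}.
$$
So for small $P$ the resolvent is uniformly bounded on $\{\operatorname{Re}z\ge2\gamma/3\}$ outside two small discs around $\Lambda_0,\bar\Lambda_0$.

The first term is holomorphic in these discs, and the second is norm continuous in $P$ on their boundaries. Thus the two Riesz projections are norm continuous and have rank one. They commute with rotations, so by continuity their ranges have modes $2$ and $-2$. On mode $2$, $L_P$ is bounded and smooth in $P$, so $\Lambda_P$ is Lipschitz. The identity $(\Lambda_P+2i\Omega_P)e_P=\mathcal K_Pe_P$ gives the support and smooth convergence of $e_P$.

On the complementary invariant subspace, the maximum principle bounds the resolvent inside the discs as well. Also $\|e^{tL_P}\|\le Ce^{Ct}$ uniformly in $P$. The quantitative Gearhart–Prüss theorem [HS] says that, on a Hilbert space, such a growth bound and a resolvent bound on $\{\operatorname{Re}z\ge c\}$ imply a semigroup bound $C'e^{ct}$, where $C'$ depends only on $c$ and those bounds. Apply it with $c=2\gamma/3\le\frac34\operatorname{Re}\Lambda_P$. ∎

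## 4. The stationary solution

Fix $2s<a<b<1$. From now on, $C$ and $c$ denote positive constants depending only on these exponents and on the fixed model and cutoffs. The integer $n_0$ is large and is chosen last. All level indices are at least $n_0$. Define
$$
\epsilon_m=m^{-a},\quad h_m=m^{a-b},\quad\kappa_m=1+m^{-b},\quad K_m=\prod_{j=n_0}^{m-1}\kappa_j,\quad r_m=e^{-m^2},
$$
$$
H_m=\operatorname{diag}(K_m,K_m,K_m^{-2}),\quad S_m=r_mH_m^{-1/2},\quad\nu_m=\epsilon_mK_m,\quad\sigma_m=\epsilon_mr_m^{5/2}.
$$
Here $\nu_m$ is the rate of level $m$ and $\sigma_m$ is its size in the energy norm. The rates increase, and $\sum m/\nu_m<\infty$. A subscript $m$ on an object of Section 3 means $P=(\epsilon_m,h_m)$.

Set
$$
\bar\Psi_n=\frac{|x|^2}2+\sum_{m\le n}\epsilon_mr_m^2\,\psi_m\circ S_m^{-1},\qquad \bar Q_m=\epsilon_mq_m\circ S_m^{-1},
$$
extending compactly supported functions periodically. Induction on $n$ shows the following.

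- For $m\le n$ and $y\in\mathcal A$, we have $\bar\Psi_n(S_my)=r_m^2\Psi_m(y)+\text{const}$.
- Between levels $m$ and $m+1$, the Hessian equals $H_{m+1}$. Inside level $n$ it equals $H_{n+1}$.

So $\bar\Psi_n$ is smooth and convex, with determinant $\bar\rho_n=1+\sum_{m\le n}\bar Q_m$. Its velocity $\bar v_n$ is azimuthal and supported near the origin. Thus $\bar\rho_n$ is stationary. By (F1), so is the uniform limit
$$
\bar\rho=1+\sum_m\bar Q_m,\qquad\text{with potential }\bar\Psi=\lim\bar\Psi_n .
$$

The $\bar Q_m$ have disjoint supports, and $\|S_m^{-1}\|\le e^{2m^2}$. Put $T=\log(e/|x-x'|)$. Treating $T\le4m^2$ and $T>4m^2$ separately gives
$$
|\bar Q_m(x)-\bar Q_m(x')|\le Cm^{-a}\min(1,e^{2m^2-T})\le Cn_0^{2s-a}T^{-s}.
$$
For large $n_0$, therefore, $\bar\rho$ satisfies the bounds of Theorem 1.

### Uniform geometry

Fix $n$. Write $\bar A=\operatorname{cof}D^2\bar\Psi_n$, $|p|_{\bar A}^2=\bar Ap\cdot p$ and $\|\zeta\|_E^2=\int|\nabla\zeta|_{\bar A}^2$. Let $\|\cdot\|_{E^*}$ be the dual norm on distributions with integral zero. Put
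$$
D_m=\operatorname{diag}(\kappa_m^{1/2},\kappa_m^{1/2},\kappa_m^{-1}),\qquad \mathcal F_m(x)=x+\chi_0(x/r_m)(D_m-I)x .
$$
Each $\mathcal F_m$ is a diffeomorphism of the torus that is $C^1$-close to the identity.

The composition $\mathcal F=\mathcal F_n\circ\dots\circ\mathcal F_{n_0}$ equals $\mathcal F_m\circ H_m^{1/2}$ on $S_mB_R\setminus S_{m+1}B_R$ for $m<n$, and on all of $S_nB_R$ for $m=n$. Elsewhere it is the identity. Hence $D\mathcal F^TD\mathcal F$ is uniformly comparable to $D^2\bar\Psi_n$, and $\det D\mathcal F$ to $1$. The Sobolev inequality gives
$$
\|W\|_{E^*}\le C\|W\|_{L^{6/5}}.\tag{4.1}
$$
The function $d(x)=\operatorname{dist}(\mathcal F(x),0)$ satisfies $|\nabla d|_{\bar A}\le C$ and $\bar v_n\cdot\nabla d=0$.

Define the mutually transposed rescalings
$$
\iota_mf=r_m^{-5/2}f\circ S_m^{-1},\qquad \iota_m^*\zeta=r_m^{1/2}\zeta\circ S_m .
$$
The map $\iota_m^*$ takes the energy on $S_m\mathcal A$ to the model energy on $\mathcal A$. Let $[\,\cdot\,]$ denote the norm of $H^3(\mathcal A)$ modulo constants.

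**Lemma 6.** Let $m\le n$. Let $f$ be admissible and supported in $\mathcal A_0$, with $\|f\|_{H^2}\le1$. Let $\zeta$ solve $\operatorname{div}(\bar A\nabla\zeta)=\iota_mf$ on $\mathbb T^3$.

**(a)** For $j\le n$ with $j\ne m$, we have $[\iota_j^*\zeta]\le C^{|j-m|}(r_{\max(j,m)}/r_{\min(j,m)})^{5/2}$.

**(b)** For real $f$ and $M=C^{n-m+1}r_m^{-5/2}$, we have $\pm D^2\zeta\le MD^2\bar\Psi_n$ and $|\zeta-\zeta(0)|\le Md^2$.

**(c)** $[\iota_m^*\zeta-G_mf]\le Ce^{-m}$.

**(d)** If $m<n$ and $f'$ satisfies the same hypotheses as $f$, then
$$
\langle\iota_{m+1}f',\zeta\rangle=\Big(\frac{r_{m+1}}{r_m}\Big)^{5/2}\Big(-5\int_{\mathbb S^2}VV'+O(e^{-m})\Big).
$$
Here $V,V'$ are spherical harmonics of degree $2$. The function $|y|^2V$ is the quadratic Taylor term of $(G_mf)\circ D_m^{-1}$ at $0$, and $|y|^{-3}V'$ is the term of that order in $G_{m+1}f'$ at infinity.

*Proof.* We may take $f,f'$ real. The solution $\zeta$ is even, and Poincaré's inequality on $\mathcal A$ gives $\|\zeta\|_E\le C$.

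*Decay between levels.* In the coordinates $x'=H_{j+1}^{1/2}x$, $\zeta$ is harmonic for $2Rr_{j+1}\le|x'|\le r_j/2$. When $j=n$, it is harmonic in the whole ball $|x'|\le r_n/2$. Put $\varrho=|x'|$, $\varrho_0=4Rr_{j+1}$ and $\varrho_1=r_j/4$. The flux through these spheres vanishes, so
$$
\zeta=\text{const}+\sum_{l\ge2\text{ even}}\big(V_l^+\varrho^l+V_l^-\varrho^{-l-1}\big),
$$
where $V_l^\pm$ are spherical harmonics of degree $l$. Set
$$
E^\pm(\varrho)=\sum_l l\,\|V_l^\pm\|_2^2\,\varrho^{\pm(2l+1)},\qquad \Phi(\varrho)=\int_{|x'|=\varrho}\zeta\,\partial_\varrho\zeta .
$$
Orthogonality gives
$$
\Phi=\sum_l\Big(l\|V_l^+\|_2^2\varrho^{2l+1}-\langle V_l^+,V_l^-\rangle-(l+1)\|V_l^-\|_2^2\varrho^{-2l-1}\Big),
$$
and therefore
$$
\tfrac12E^+-2E^-\le\Phi\le2E^+-E^-.\tag{4.2}
$$
By interior estimates, $E^+(\varrho)+E^-(\varrho)$ is at most $C$ times the energy in $\{\varrho/2<|x'|<2\varrho\}$.

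If the source lies outside the sphere, $\Phi(\varrho)$ is the energy inside it. For $\varrho_0\le\varrho\le\varrho_1$ we get
$$
\Phi(\varrho)\le2(\varrho/\varrho_1)^5E^+(\varrho_1)\le C(\varrho/\varrho_1)^5\Phi(2\varrho_1).
$$
When $j=n$, this holds for all $\varrho\le\varrho_1$. If the source lies inside, $-\Phi(\varrho)$ is the energy outside, and
$$
|\Phi(\varrho)|\le2(\varrho_0/\varrho)^5E^-(\varrho_0)\le C(\varrho_0/\varrho)^5|\Phi(\varrho_0/2)|.
$$
Iterating over the intervening levels and using interior regularity proves (a).

*Proof of (b).* The same iteration gives, for every $\varrho>0$,
$$
\int_{\{d<\varrho\}}|\nabla\zeta|_{\bar A}^2\le C^{n-m+1}(\varrho/r_m)^5 .
$$
Near a point where $d=\varrho$, use the coordinates $H_j^{1/2}x/\varrho$ of the adjacent level. On a ball of fixed radius, the coefficients are uniformly elliptic and uniformly smooth. Interior $H^4$ estimates and $H^4\subset C^2$ give the Hessian bound and $|\nabla\zeta|_{\bar A}\le Md$. Integrating along preimages of rays under $\mathcal F$ gives the bound on $\zeta-\zeta(0)$.

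*Proof of (c).* We have $G_mf=G_mf(0)+O(|y|^2)$ near $0$ and $G_mf=O(|y|^{-3})$ near infinity, with the corresponding derivative bounds. Cut it off on dyadic shells so that it is constant for $|y|\le e^{-m}$ and zero for $|y|\ge2e^m$. The region between these radii meets no other level.

The resulting error in the equation has integral zero on each shell. Its size is $O(1)$ on the inner shell and $O(e^{-5m})$ on the outer one. By Poincaré's inequality on each shell, its dual energy norm is $O(e^{-5m/2})$. The energy estimate and interior regularity give (c).

*Proof of (d).* Let $\zeta'$ have source $\iota_{m+1}f'$, and use primes for its coefficients. Green's formula between levels $m$ and $m+1$ gives
$$
\langle\iota_{m+1}f',\zeta\rangle=\sum_l(2l+1)\big(\langle V_l^-,V_l'^+\rangle-\langle V_l^+,V_l'^-\rangle\big).
$$
By (4.2), $E^-(\varrho_0)\le2E^+(\varrho_0)\le C(\varrho_0/\varrho_1)^5$. Also $E'^+(\varrho_0)\le C(\varrho_0/\varrho_1)^5$. So the terms of the first kind sum to $O((\varrho_0/\varrho_1)^5)$.

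Since $E^+(\varrho_1)+E'^-(\varrho_0)\le C$, the terms of the second kind with $l\ge4$ sum to $O((\varrho_0/\varrho_1)^{9/2})$. Finally, apply (c) to the Cauchy data on the spheres of radii $\varrho_1$ and $\varrho_0$. This gives
$$
V_2^+=r_m^{-5/2}(V+O(e^{-m})),\qquad V_2'^-=r_{m+1}^{5/2}(V'+O(e^{-m})),
$$
and (d) follows. ∎

## 5. A reduced system for weak solutions

Fix $N>n_0$ and a real admissible $\xi^0$, supported in $\mathcal A_0$, with $\|\xi^0\|_\infty\le\sigma_{N+1}$. Let $\rho$ be any global even bounded weak solution with datum $\bar\rho_N+\iota_N\xi^0$. Let $\Psi$ be its potential and $X_t$ its flow.

For $j<N$, let $Q_j(t)$ be $\bar Q_j$ transported by this flow. Let $Q_N(t)$ be the transport of $\bar Q_N+\iota_N\xi^0$. By (F3), these functions are admissible and $\rho=1+\sum_{j\le N}Q_j$.

Fix smooth radial $\chi_1,\chi_2$ supported in $\mathcal A_1$, with $0\le\chi_1\le1$, $\chi_1=1$ near $\mathcal A_0$, and $\int\chi_2=1$. Put $\Pi w=\chi_1w-\chi_2\int\chi_1w$, and define
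$$
w_j=Q_j-\bar Q_j,\qquad \tilde w_j=r_j^{5/2}w_j\circ S_j,\qquad \xi_j=\Pi\tilde w_j\in\mathcal H,\qquad z_j=\ell_j\xi_j .
$$
For $n\le N$, let $O_n=\mathbb T^3\setminus S_{n+1}B_R$ and
$$
I_n(t)=\nu_n\int_0^t\Big(\int_{O_n}|\nabla(\Psi-\bar\Psi_n)|_{\bar A}^2\Big)^{1/2}dt',\qquad \Theta_n=I_n+\sigma_{n+1}.
$$
Since $\bar\Psi_n=\bar\Psi$ on $O_n$, we have $I_{n-1}\le I_n$.

The generator at level $m$ will be
$$
\mathcal G_m=-(K_m-1)\partial_\theta+\nu_mL_m .
$$
Its eigenvalue on $e_m$ is $\lambda_m=-2i(K_m-1)+\nu_m\Lambda_m$. Put $\gamma_m=\operatorname{Re}\lambda_m$, which is comparable to $\nu_m$. Rigid rotations are isometries commuting with $L_m$, so Lemma 5 gives
$$
\|e^{t\mathcal G_m}\|\le Ce^{\gamma_mt},\qquad \|e^{t\mathcal G_m}\xi^\circ\|\le Ce^{3\gamma_mt/4}\|\xi\|.\tag{5.1}
$$
Moreover $\Lambda_{m+1}-\Lambda_m=O(1/m)$, $\nu_{m+1}/\nu_m=1+m^{-b}+O(1/m)$ and $K_{m+1}-K_m=h_m\nu_m$. Hence
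$$
1-\frac{\gamma_m}{\gamma_{m+1}}\ge\tfrac12m^{-b},\qquad |\lambda_{m+1}-\lambda_m|\le Cm^{a-b}\nu_m .\tag{5.2}
$$

**Proposition 7.** Let $n\le N$. While $I_n\le\sigma_n$, we have for $m\le n$
$$
\dot\xi_m=\mathcal G_m\xi_m+\nu_mF_m,\qquad F_m=\sum_{j\le n}B_{mj}\xi_j+R_m,\qquad \|R_m\|\le C^{n-m+1}\frac{\Theta_n^2}{\sigma_m}.\tag{5.3}
$$
For every $\eta>0$,
$$
\dot I_n\le\nu_n\Big[\big(\eta+C(I_n/\sigma_n)^{2/3}\big)I_n+C_\eta\Big(\sum_{j\le n}\|\xi_j\|+\sigma_{n+1}\Big)\Big].\tag{5.4}
$$
The real operators $B_{mj}$ depend on $n$ but not on time, and satisfy
$$
\|B_{mm}\|\le Ce^{-m},\qquad \|B_{mj}\|\le C^{|j-m|}\frac{\sigma_{\max(j,m)}}{\sigma_{\min(j,m)}}\quad(j\ne m).\tag{5.5}
$$
If $n>n_0$, then
$$
|\ell_{n-1}B_{n-1,n}e_n|\ge c\frac{\sigma_n}{\sigma_{n-1}},\qquad |\ell_{n-1}B_{n-1,n}\bar e_n|\le Ce^{-n}\frac{\sigma_n}{\sigma_{n-1}}.\tag{5.6}
$$

*Proof.* Put $\phi=\Psi-\bar\Psi_n$, so that $v=\bar v_n+J\nabla\phi$.

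**Step 1: displacement of particles.** Define
$$
\mathcal J_j(x)=\nu_j\int_0^t(1_{S_j\mathcal A}|\nabla\phi|_{\bar A})(t',X_{t'}(x))\,dt',\qquad
\mathcal J(x)=\nu_n\int_0^t(1_{O_n}|\nabla\phi|_{\bar A})(t',X_{t'}(x))\,dt'.
$$
Then $\sum_{j\le n}\mathcal J_j\le\mathcal J$ and $\|\mathcal J\|_2\le I_n$.

On level $j$ and everywhere outside it, $|Jp\cdot p'|\le CK_j|p|_{\bar A}|p'|_{\bar A}$. The field $\bar v_n$ annihilates axisymmetric functions. So for axisymmetric $F\in C_c^1(\mathcal A)$ and $j\le n$, almost everywhere,
$$
|F(S_j^{-1}X_t(x))-F(S_j^{-1}x)|\le C\|F\|_{C^1}\frac{\mathcal J_j(x)}{\epsilon_jr_j}.\tag{5.7}
$$
The same argument applied to $(d-Cr_j)_+$ gives
$$
d(X_t(x))\le C\big(r_j+\mathcal J(x)/\epsilon_j\big)\qquad(x\in S_jB_R,\ j\le n+1).\tag{5.8}
$$
Taking $F=q_j$ in (5.7) yields
$$
\|\xi_j\|_{L^2}+\|\tilde w_j\|_{L^2(\mathcal A)}\le Cr_j\|w_j\|_2\le C\big(\|\mathcal J_j\|_2+1_{j=N}\,\sigma_{N+1}\big).\tag{5.9}
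$$
In particular, $\sum_{j\le n}\|\xi_j\|_{L^2}^2\le C\Theta_n^2$.

**Step 2: the rest of the density.** Write
$$
\rho-\bar\rho_n=\sum_{j\le n}\iota_j\xi_j+W,\qquad W=\sum_{j\le n}(w_j-\iota_j\xi_j)+\sum_{n<j\le N}Q_j .
$$
The function $W$ has integral zero. We claim that
$$
\|W\|_{L^{6/5}}\le C\big(I_n^{5/3}\sigma_n^{-2/3}+\sigma_{n+1}\big),\qquad \int|W|d^2\le C\Theta_n^2/\epsilon_n .\tag{5.10}
$$

For $j\le n$ put $Q_j'=(1-\chi_1\circ S_j^{-1})Q_j$. Then
$$
w_j-\iota_j\xi_j=Q_j'-r_j^{-3}(\chi_2\circ S_j^{-1})\int Q_j' .
$$
Let $\mathcal B_j$ be the set of $x\in S_j\mathcal A_0$ with $\chi_1(S_j^{-1}X_t(x))\ne1$. These sets are disjoint, and $Q_j'$ is carried by the particles starting in $\mathcal B_j$.

Apply (5.7) to a cutoff equal to $1$ on $\mathcal A_0$ and supported in $\{\chi_1=1\}$. It gives $\mathcal J\ge c\epsilon_jr_j$ on $\mathcal B_j$. Therefore $|\mathcal B_j|\le Cr_j^3\min(1,I_n^2/\sigma_j^2)$. Together with $|Q_j|\le C\epsilon_j$ and (5.8), this gives
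$$
\|w_j-\iota_j\xi_j\|_{L^{6/5}}\le CI_n^{5/3}\sigma_j^{-2/3},\qquad \int|w_j-\iota_j\xi_j|\,d^2\le\frac C{\epsilon_j}\int_{\mathcal B_j}\mathcal J^2 .
$$
The sum $\sum_{j>n}Q_j$ is bounded by $C\epsilon_{n+1}$ and is carried by particles starting in $S_{n+1}B_R$. Its $L^{6/5}$ norm is thus at most $C\sigma_{n+1}$. By (5.8), its contribution to the second integral is at most $C(\sigma_{n+1}^2+I_n^2)/\epsilon_{n+1}$. Summing proves (5.10).

**Step 3: the energy.** Poincaré's inequality on the disjoint annuli $S_j\mathcal A$ gives
$$
\Big\|\sum_{j\le n}\iota_j\xi_j\Big\|_{E^*}^2\le C\sum_{j\le n}\|\xi_j\|_{H^{-1}}^2 .
$$
Apply Lemma 3 with reference potential $\bar\Psi_n$. By (2.1),
$$
\|\phi\|_E\le3\|\rho-\bar\rho_n\|_{E^*},\qquad \mathcal E\le3\|\rho-\bar\rho_n\|_{E^*}^2 .
$$
Now (4.1), (5.9) and (5.10) show that
$$
\|\phi\|_E^2+\mathcal E\le C\Theta_n^2.\tag{5.11}
$$
Since $\dot I_n\le\nu_n\|\phi\|_E$, the same estimates and the interpolation inequality $\|\xi\|_{H^{-1}}\le\eta\|\xi\|_{L^2}+C_\eta\|\xi\|$ give (5.4).

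**Step 4: the evolution.** Put $\tilde\phi=\iota_m^*\phi$. On $\mathcal A$, the transport equation for $Q_m$ reads
$$
\partial_t\tilde w_m+(K_m-1+\nu_m\Omega_m)\partial_\theta\tilde w_m=\nu_mg_m\partial_\theta\tilde\phi-\frac{\nu_m}{\sigma_m}\operatorname{div}(\tilde w_mJ\nabla\tilde\phi).
$$
Apply $\Pi$. It commutes with the operator on the left and fixes $g_m\partial_\theta\tilde\phi$. By $H^3\subset C^1$, (5.9) and (5.11), the last term contributes at most $C\Theta_n^2/\sigma_m$ to $\|R_m\|$.

To treat $g_m\partial_\theta\tilde\phi$, take a real even $\varphi$ with $\|\varphi\|_{H^3}\le1$. Put $f=-g_m\partial_\theta\varphi$, and let $\zeta$ be as in Lemma 6. Then
$$
\langle g_m\partial_\theta\tilde\phi,\varphi\rangle=\langle\operatorname{div}(\bar A\nabla\phi),\zeta\rangle=\sum_{j\le n}\langle\xi_j,\iota_j^*\zeta\rangle+\langle W-\mathcal N,\zeta\rangle .
$$
By Lemma 6(b), (2.2), (5.10) and (5.11), the last pairing is bounded by $C^{n-m+1}r_m^{-5/2}\Theta_n^2/\epsilon_n$. Since $\epsilon_m/\epsilon_n\le2^{n-m}$, this is the bound required for $R_m$.

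We have $\langle\xi,G_mf\rangle=\langle\mathcal K_m\xi,\varphi\rangle$. So (5.3) holds with
$$
\langle B_{mj}\xi,\varphi\rangle=\langle\xi,\ \iota_j^*\zeta-1_{j=m}G_mf\rangle .
$$
Parts (a) and (c) of Lemma 6 give (5.5).

Finally, use Lemma 6(d) with $f=-g_{n-1}\partial_\theta\varphi_{n-1}$. For $f'=e_n$, Lemmas 4 and 5 show that $V$ and $V'$ converge, as $n\to\infty$, to nonzero multiples of $\bar Y$ and $Y$. For $f'=\bar e_n$, both have mode $-2$, so $\int VV'=0$. This proves (5.6). ∎

Each $\xi_m$ is bounded in $L^2$ and Lipschitz in time with values in $\mathcal H$. Duhamel's formula therefore applies to (5.3).

## 6. Passing the instability outward

Put $\pi_m=(m!)^2\sigma_m$. For $j<m$ we have $\sigma_m/\sigma_j\le e^{-5m(m-j)/2}$. Thus (5.5) and geometric summation give
$$
\sum_{j>m}\|B_{mj}\|\frac{\pi_m}{\pi_j}\le\frac C{m^2},\qquad \sum_{j\le m}\|B_{mj}\|\frac{\pi_m}{\pi_j}\le Ce^{-m},\qquad \sum_{j<m}\frac{\pi_m}{\pi_j}\le e^{-m}.\tag{6.1}
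$$
Given a small $\omega>0$, call level $n$ *primed* at time $t$ if, at that time,
$$
I_n\le\sigma_{n+1},\qquad \max_{m\le n}\pi_m\|\xi_m\|\le\pi_{n+1}\sigma_{n+1},\qquad |z_n|\ge\frac{\sigma_{n+1}^2}{\omega\,\sigma_n}.\tag{6.2}
$$

**Proposition 8.** There are $\omega$ and arbitrarily large $n_0$, independent of $N$ and of the solution, with the following property. If $n_0<n\le N$ and level $n$ is primed at $t_0$, then level $n-1$ is primed at some time $t_1\in[t_0,t_0+Cn/\nu_n]$. Moreover $|z_n(t_1)|\ge\omega\sigma_n/2$.

*Proof.* We choose a constant $C_1\ge3$, then $\omega$ small with $2C_1^2\omega\le\omega^{1/2}$, and then $n_0$. The constants $C$ below do not depend on these choices.

Use the time variable $\tau=\gamma_n(t-t_0)$. Put $Z(\tau)=|z_n(t_0)|e^\tau$, and define $\tau_1$ by $Z(\tau_1)=\omega\sigma_n$. Let $t_1$ be the corresponding time. The ratio $\mu=\sigma_{n+1}/\sigma_n$ is comparable to $e^{-5n}$, and (6.2) gives
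$$
\omega^{-1}\mu^2\le Z(0)/\sigma_n\le Cn^2\mu^2 .
$$
Hence $9n\le\tau_1\le11n$ and $e^{\tau_1}\le\mu^{-2}$.

Let $[0,\tau_*]\subset[0,\tau_1]$ be the maximal interval on which
$$
\Theta_n\le C_1\big(Z+\sigma_{n+1}e^{\tau/4}\big).\tag{6.3}
$$
On this interval $\Theta_n\le\omega^{1/2}\sigma_n$, so Proposition 7 applies. Also
$$
\frac{\Theta_n^2}{\sigma_nZ}\le\omega^{1/2}k(\tau),\qquad k=e^{\tau-\tau_1}+e^{-\tau/2},\qquad \int_0^{\tau_1}k\le3.\tag{6.4}
$$

**Step 1: the outer levels.** Set
$$
y_m=\frac{\pi_m\|\xi_m\|}{\pi_nZ},\qquad y=\max_{m\le n}y_m .
$$
Then $y(0)\le n^2$. By (5.3), (6.1) and (6.4),
$$
\frac{\pi_m\|F_m\|}{\pi_nZ}\le\frac C{m^2}(y+1)\quad(m<n),\qquad \frac{\|F_n\|}Z\le C\big(e^{-n}y+\omega^{1/2}k\big).\tag{6.5}
$$
Put $\delta=\frac14n^{-b}$, $\Gamma(\tau)=1+n^2e^{-\delta\tau}$ and $y_*=\sup_{[0,\tau_*]}y/\Gamma$.

For $m<n$, (5.2) gives $1-\gamma_m/\gamma_n-\delta\ge\frac14m^{-b}$. Also $\Gamma(\tau')\le e^{\delta(\tau-\tau')}\Gamma(\tau)$ for $\tau'\le\tau$. Duhamel's formula and (5.1) therefore give
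$$
y_m\le C\Gamma+Cm^{b-2}(y_*+1)\Gamma\qquad(m<n).
$$
For $m=n$, split the initial value into its leading mode and its remainder. This gives
$$
y_n\le C(1+n^2e^{-\tau/4})+Cn^3e^{-n}y_* .
$$
For large $n_0$ we conclude that $y_*\le C+y_*/2$. Thus
$$
y\le C\Gamma.\tag{6.6}
$$

**Step 2: growth at level $n$.** By (6.5) and (6.6),
$$
\int_0^{\tau_*}\frac{\|F_n\|}Z\,d\tau\le C\omega^{1/2}.\tag{6.7}
$$
Put $k_1=n^4e^{-\tau/11}+e^{\tau-\tau_1}$, and note that $e^{-n}\le e^{-\tau/11}$. Apply Duhamel's formula to the two spectral components of $\xi_n$. Using (5.1) and (6.5)–(6.7), we obtain
$$
\big||z_n|-Z\big|\le C\omega^{1/2}Z,\qquad \|\xi_n^\circ\|\le Ck_1Z.\tag{6.8}
$$
If $n^4e^{-\tau/11}\ge1$, then $e^\tau\le n^{44}$. Hence in all cases
$$
k_1Z\le2Z+n^{48}Z(0)\le2Z+\sigma_{n+1}.
$$
Together with (6.1) and (6.6), this gives $\sum_{j\le n}\|\xi_j\|\le C(Z+\sigma_{n+1})$.

Now fix $\eta$ small in (5.4). For small $\omega$ we get
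$$
\frac{dI_n}{d\tau}\le\frac18I_n+C(Z+\sigma_{n+1}).
$$
Consequently $\Theta_n\le C_0(Z+\sigma_{n+1}e^{\tau/4})$, with $C_0$ independent of $C_1$ and $\omega$. The choice $C_1=2C_0+3$ makes this a strict improvement of (6.3). So $\tau_*=\tau_1$.

At $\tau_1$ we have $|z_n|\ge\frac34\omega\sigma_n$ and $I_{n-1}\le I_n\le\sigma_n$. Since $\delta\tau_1\ge2n^{1-b}$, we also have $\Gamma(\tau_1)\le2$. So (6.6) gives
$$
\pi_m\|\xi_m\|\le C\omega\pi_n\sigma_n\le\pi_n\sigma_n .
$$
The first two conditions of (6.2) thus hold for level $n-1$.

**Step 3: the resonant signal.** Put
$$
\mu'=\frac{\sigma_n}{\sigma_{n-1}},\qquad \beta=\ell_{n-1}B_{n-1,n}e_n,\qquad \alpha=\frac{\nu_{n-1}\beta}{\lambda_n-\lambda_{n-1}} .
$$
By (5.2), (5.5) and (5.6),
$$
cn^{b-a}\mu'\le|\alpha|\le Cn^b\mu'.\tag{6.9}
$$
The variable $\tilde z=z_{n-1}-\alpha z_n$ satisfies
$$
\frac{d\tilde z}{dt}=\lambda_{n-1}\tilde z+\nu_{n-1}\big(\ell_{n-1}F_{n-1}-\beta z_n\big)-\alpha\nu_n\ell_nF_n .
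$$

Write $\xi_n=z_ne_n+\bar z_n\bar e_n+\xi_n^\circ$. The expression $\ell_{n-1}F_{n-1}-\beta z_n$ has four contributions. After division by $\mu'Z$, they are bounded as follows:

- the term $\bar z_n\bar e_n$ by $Ce^{-n}$, using (5.6);
- the term $\xi_n^\circ$ by $Ck_1$, using (6.8);
- the levels $j\le n-1$ by $Cn^4e^{-n}$, using (6.1), (6.6) and $\pi_n/\pi_{n-1}=n^2\mu'$;
- the term $R_{n-1}$ by $Ck$, using (6.4).

Their sum is at most $Ck_1$.

Also $|\tilde z(t_0)|\le Cn^4\mu'Z(0)$ and $1-\gamma_{n-1}/\gamma_n\ge2\delta$. Integrating the equation and using (6.7), we find
$$
\frac{|\tilde z(t_1)|}{Z(\tau_1)}\le C\mu'\Big(n^4e^{-2\delta\tau_1}+\int_0^{\tau_1}e^{-2\delta(\tau_1-\tau)}k_1\,d\tau\Big)+C\omega^{1/2}|\alpha|\le C\mu'+C\omega^{1/2}|\alpha| .
$$
By (6.9) and $b>a$, the right side is at most $|\alpha|/4$ when $\omega$ is small and $n_0$ is large. Therefore
$$
|z_{n-1}(t_1)|\ge\tfrac12|\alpha|\,\omega\sigma_n\ge c\,\omega n^{b-a}\frac{\sigma_n^2}{\sigma_{n-1}}\ge\frac{\sigma_n^2}{\omega\,\sigma_{n-1}}
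$$
for large $n_0$. This is the third condition of (6.2). ∎

## 7. Proof of Theorem 1

For each $N>n_0$ take
$$
\xi^0=\frac{\sigma_{N+1}^2}{\omega\,\sigma_N}(e_N+\bar e_N).
$$
For large $n_0$ we have $\|\xi^0\|_\infty\le\sigma_{N+1}$. By (F2) there is a global even solution $\rho^N$ with datum $\bar\rho_N+\iota_N\xi^0$. These data are positive, smooth, and converge uniformly to $\bar\rho$.

At time $0$ we have $I_N=0$, $\xi_N=\xi^0$, and $\xi_m=0$ for $m<N$. Since $C/\omega\le(N+1)^2$, level $N$ is primed.

Apply Proposition 8 successively to the levels $N,N-1,\dots,n_0+1$. For each $n$ with $n_0<n<N$, it gives $|z_n|\ge\omega\sigma_n/2$ at some time not exceeding
$$
T_n=C\sum_{j\ge n}\frac j{\nu_j}.
$$
The numbers $T_n$ do not depend on $N$, and they tend to $0$.

By (5.9), $|z_n|\le C\|\mathcal J_n\|_2$. Also $\bar\Psi_n=\bar\Psi$ on $S_n\mathcal A$. Hence
$$
\int_0^{T_n}\big\|\nabla\Psi[\rho^N(t)]-\nabla\bar\Psi\big\|_{L^2}\,dt\ge c_n>0,
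$$
with $c_n$ independent of $N$.

The solutions $\rho^N$ are uniformly bounded by (F3). By (F1), a subsequence converges to a global bounded weak solution $\rho$ with $\rho(0)=\bar\rho$. By (F1) and dominated convergence, the last inequality holds for $\rho$ and every $n>n_0$. So $\rho$ is not stationary on any interval $[0,T]$.

By (F3), $\rho(t)$ is the transport of $\bar\rho$ by a measure-preserving flow. The required bounds on $\bar\rho$ were proved in Section 4. ∎
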